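\documentclass{article}
\usepackage{amsmath,amssymb,latexsym,amsthm}

\newenvironment{rmk}{\begin{trivlist}\item[]{\bf Remark:} }{\end{trivlist}}
\newenvironment{ex}{\begin{trivlist}\item[]{\bf Example:} }{\end{trivlist}}
\newenvironment{prf}{\begin{trivlist}\item[]{\bf Proof:} }{\hfill $\blacksquare$ \end{trivlist}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\re}{\mathop{\rm Re}\nolimits}
\newcommand{\im}{\mathop{\rm Im}\nolimits}
\newcommand{\pr}{\mathop{\rm pr}\nolimits}

\begin{document}

\title{\bf Compact generalised $G_2$--manifolds\\ with holonomy $G_2\times G_2$}
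\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent A weakly integrable generalised $G_2$--structure is a constrained critical point of Hitchin's volume functional on forms of mixed degree. It determines two metric connections with opposite, closed, skew--symmetric torsion, each with holonomy contained in $G_2$. On infinitely many closed, simply--connected 7--manifolds we construct such structures, of both even and odd type, for which both holonomy groups are equal to $G_2$. The manifolds are circle bundles over resolutions of finite quotients of $S^3\times S^3$. We remove the obstructions to the construction by varying the cohomology class of the torsion and by balancing the circle bundle against its $T$--dual.
\end{abstract}

\section{Introduction}

Building on Hitchin's theory of stable forms~\cite{hi01},~\cite{hi03}, Witt~\cite{wi} introduced a geometry on 7--manifolds whose structure group is $G_2\times G_2\subset Spin(7,7)$. It is defined by an even or odd form $\rho$, which has a companion $\hat\rho$ of the opposite parity. Given a closed 3--form $H$ and $d_H=d+H\wedge$, there are two variational problems. Over a closed manifold, the unconstrained one only reproduces metrics with holonomy in $G_2$. The constrained one leads to the equation of {\em weak integrability},
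\begin{equation}\label{weak}
d_H\rho=\lambda\hat\rho,\qquad\lambda\in\R\setminus\{0\},
\end{equation}
whose solutions always have torsion. They carry two metric connections $\nabla^\pm$ with opposite closed torsion forms, each preserving a $G_2$--structure. Witt left the construction of examples as an open problem.

The problem was taken up by Fino and Tomassini~\cite{ft} by means of $SU(3)$--structures. The best known compact solutions are the string backgrounds $S^3\times T^4$, $S^3\times K3$ and $S^3\times S^3\times S^1$, for which the holonomy of $\nabla^\pm$ is trivial or $SU(2)$. Recent work has concentrated on the weaker requirement that {\em one} connection with closed skew--symmetric torsion preserves a $G_2$--structure~\cite{fmr},~\cite{ff1},~\cite{ff2},~\cite{ks}. Further compact examples of that kind come from lower dimensions (see for instance~\cite{dgs},~\cite{all},~\cite{pr}), and their holonomy is again reducible. None of this tells us whether the group $G_2\times G_2$ itself occurs on a compact manifold. This is the counterpart of the question which Joyce~\cite{jo} settled for $G_2$.

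In this paper we show that it does. Our main result, Theorem~\ref{main}, states that {\em for every $n\geq6$ there is a closed, simply--connected 7--manifold with $b_2=2n-3$ which carries solutions of~{\rm(\ref{weak})}, of even and of odd type, with}
$$
{\rm Hol}(\nabla^+)={\rm Hol}(\nabla^-)=G_2.
$$

We begin by linearising~(\ref{weak}). The linearised operator is not elliptic, but it commutes with a Laplacian and can be diagonalised by hand (Proposition~\ref{linear}). For $\lambda=0$, the commutation relations behind this are closely related to the K\"ahler identities of~\cite{acsst}.

Next we need a solution to deform. We resolve the orbifold $(S^3\times S^3)/(\Z_n\times\Z_n)$ and obtain a 6--manifold $N$ such that $S^1\times N$ is weakly integrable, with holonomy $SU(2)$ for both connections. Here we use the generalised Monge--Amp\`ere equation of~\cite{ghr},~\cite{hlruz}, and solve it by the method familiar from the Kummer construction~\cite{bm},~\cite{do}.

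We then replace $S^1\times N$ by a circle bundle with small curvature. The idea of reaching $G_2$ in this way is due to Foscolo, Haskins and Nordstr\"om~\cite{fhn}, who worked without torsion over a non--compact base. Over a compact base we meet three kinds of obstruction. Those which come from the exceptional divisors are cancelled by changing the class of $H$. Those which come from the torus action on $N$ are excluded by a finite symmetry. The last one belongs to the length of the circle. To cancel it we make the $T$--dual bundle non--trivial as well, for the two curvatures contribute with opposite signs. Finally, a first order computation shows that no parallel subbundle of either connection survives the deformation, and $T$--duality takes us from odd to even type.

Our examples are invariant under a 3--torus. Their torsion defines a real cohomology class, and we do not address the question whether it can be made integral.

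\section{The linearised integrability condition}

\subsection{Forms and spinors}

We recall what we need from~\cite{wi}. Over an oriented 7--manifold, $E=T\oplus T^*$ acts on forms by $(Y+\zeta)\bullet\tau=Y\llcorner\tau+\zeta\wedge\tau$. Let $\sigma$ be $+1$ in degrees $0,3$ mod $4$ and $-1$ otherwise. The pairing $\langle\alpha,\beta\rangle=(\alpha\wedge\sigma\beta)_7$ is symmetric. Both $E$ and $\mf{spin}(E)$ act by skew operators, and $d_H$ is symmetric after integration. For a section $u=Y+\zeta$ of $E$ we put
$$
\LL_u=d_H\circ u\bullet{}+u\bullet d_H=\mc{L}_Y+(d\zeta+Y\llcorner H)\wedge.
$$

Let $\Delta$ be the real spinor bundle of a metric $g$ and $[\,\cdot\,]$ the usual map from $\Delta\otimes\Delta$ to forms. A {\em generalised $G_2$--structure} is a form
$$
\rho=e^{-\phi}e^{b/2}\wedge[\Psi_+\otimes\Psi_-]^{ev,od}
$$
given by a metric, a function $\phi$, a 2--form $b$ and two unit spinors. Taking the other parity gives $\hat\rho$. Such forms make up an open set on which $\R^*\times Spin(7,7)$ acts with open orbits. The map $\rho\mapsto\hat\rho$ is equivariant, and $\langle\hat\rho,\cdot\,\rangle$ is the derivative of a $Spin(7,7)$--invariant volume form $\mc{Q}(\rho)$. In dimension 8, the same expression defines a {\em generalised $Spin(7)$--structure}. In either case $\nabla^\pm$ denotes the metric connection with torsion $\pm(H+db/2)$.

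\begin{thm}\label{witt}{\rm\cite[Sections 4 and 5]{wi}}
If a generalised $G_2$--structure satisfies~{\rm(\ref{weak})}, or if a generalised $Spin(7)$--structure is $d_H$--closed, then $\nabla^\pm\Psi_\pm=0$. For $b=0$, the Ricci tensor is given by ${\rm Ric}(Y,Y)=-2\,{\rm Hess}\,\phi(Y,Y)+\frac14|Y\llcorner H|^2$.
\end{thm}

For the rest of this section, $\rho$ solves~(\ref{weak}) on a closed connected manifold. Absorbing $db/2$ into $H$, we assume $b=0$. Then $\hat\rho=\Box\rho$ for the involution $\Box=\star\sigma$, and $(\alpha,\beta)=\int\langle\Box\alpha,\beta\rangle$ is the $L^2$--product. We identify the forms of the same parity as $\rho$ with $\Delta\otimes\Delta$.

The maps $\pi_\pm(Y)=\mp Y+Y^\flat$ identify $T$ with subbundles $V_\pm$ of $E$. The action of $V_+$ commutes with $\Box$ and that of $V_-$ anticommutes. Up to sign, the operators
$$
c_\pm(Y)=\Box\,\pi_\pm(Y)\bullet
$$
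are Clifford multiplication on the first and on the second factor of $\Delta\otimes\Delta$. The splittings $\Delta=\R\Psi_\pm\oplus T\cdot\Psi_\pm$ give four summands ${\bf 1}\otimes{\bf 1}$, ${\bf 7}\otimes{\bf 1}$, ${\bf 1}\otimes{\bf 7}$ and ${\bf 7}\otimes{\bf 7}$. A section of the last one can be written uniquely as
$$
h=\underline{h}\cdot\rho=\sum\underline{h}_{ij}\,c_+(e_i)c_-(e_j)\rho
$$
for a tensor $\underline{h}$. Under $\mf{spin}(E)\to\Delta\otimes\Delta$, $A\mapsto A\bullet\rho$, this summand is the image of $V_+\otimes V_-$. In particular, the ${\bf 7}\otimes{\bf 7}$--part of $\beta\wedge\rho$ is a fixed multiple of $\beta\cdot\rho$ for any 2--form $\beta$.

We introduce the self--adjoint operators
$$
D_\pm=\Box d_H\pm d_H\Box.
$$
As $d_H^2=0$, they commute and have the same square, which we denote by $D^2$. Since $d_H\hat\rho=0$, we have $D_\pm\rho=\lambda\rho$. Up to sign, $D_\pm$ is the Dirac operator
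\begin{equation}\label{dirac}
\sum e_i\cdot(\nabla^+\otimes\nabla^-)_{e_i}\mp\tfrac12H\cdot{}
\end{equation}
with Clifford multiplication on the first factor for $D_+$ and on the second for $D_-$ (see~\cite{bi} or~\cite[Section 4.2]{wi}). In particular, it is elliptic.

\begin{lem}\label{comm}
The following statements hold, and so do those obtained by exchanging the two factors.

{\rm(i)} $D_-$ commutes with every $\nabla^+$--parallel endomorphism of the first factor.

{\rm(ii)} $D_+(e^{-\phi}\Psi_+\otimes\chi)=\lambda e^{-\phi}\Psi_+\otimes\chi\pm e^{-\phi}\sum e_i\cdot\Psi_+\otimes\nabla^-_{e_i}\chi$ for any spinor $\chi$.

{\rm(iii)} If $\nabla^+Y=0$, then $dY^\flat=Y\llcorner H$, $\LL_{\pi_+(Y)}=-\mc{L}_Y$ and
$$
D_+c_+(Y)+c_+(Y)D_+=-2\mc{L}_Y.
$$
For $\nabla^-$, the first two of these identities change sign.

{\rm(iv)} If $D^2h=\lambda^2h$, then the contraction of $e^\phi h$ with any $\nabla^+$--parallel spinor in the first factor is $\nabla^-$--parallel.
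\end{lem}

\begin{prf}
Assertion (i) is clear from~(\ref{dirac}). So is (ii), once we use $D_+\rho=\lambda\rho$ to identify the term without derivatives of $\chi$. In (iii), $Y$ is a Killing field with $dY^\flat=Y\llcorner H$, and the anticommutator equals $\LL_{\pi_+(Y)}+\Box\LL_{\pi_+(Y)}\Box$. For (iv), let $\chi$ be the contraction. By (i), $k=e^{-\phi}\Psi_+\otimes\chi$ satisfies $D^2k=\lambda^2k$. Hence $\|D_+k\|^2=\lambda^2\|k\|^2$, and (ii) gives $\nabla^-\chi=0$.
\end{prf}

\subsection{Infinitesimal deformations}

Let $J$ be $-1$ on ${\bf 7}\otimes{\bf 7}$ and $+1$ on the other summands. By equivariance, the derivative of $\rho\mapsto\hat\rho$ sends $A\bullet\rho$ to $A\bullet\hat\rho$ for $A\in\R\oplus\mf{spin}(E)$, so it equals $\Box J$. The linearisation of $\Box(d_H\rho-\lambda\hat\rho)$ is therefore the symmetric operator
$$
L=\tfrac12(D_++D_-)-\lambda J,
$$
and for a section $A$ of $\R\oplus\mf{spin}(E)$ we have
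\begin{equation}\label{LA}
L(A\bullet\rho)=\Box\,[d_H,A\bullet]\rho.
\end{equation}
The kernel of $L$ contains $\rho$, the forms $\beta\wedge\rho$ for closed 2--forms $\beta$, and the space $\mc{G}$ of all $\LL_u\rho$. If $a=c_\pm(Y)\rho$, the definitions give
\begin{equation}\label{gauge}
2\,\LL_{\pi_\pm(Y)}\rho=(D_+-D_-\pm2\lambda)a.
\end{equation}
Together with Lemma~\ref{comm}~(ii), this allows us to recover the connection $\nabla^+$ from $\LL$:
\begin{equation}\label{conn}
\big(\LL_{\pi_+(Y)}\rho\big)_{{\bf 7}\otimes{\bf 7}}=\pm\tfrac12\sum c_+(\nabla^+_{e_i}Y)\,c_-(e_i)\rho.
\end{equation}
A similar formula holds for $\nabla^-$.

\begin{definition}
The space of {\em infinitesimal deformations} of $\rho$ is
$$
\mc{K}=\{h\in\Gamma({\bf 7}\otimes{\bf 7})\:|\:D_+h=D_-h=-\lambda h\}.
$$
\end{definition}

\begin{prp}\label{linear}
{\rm(i)} There is an orthogonal decomposition $\ker L=\mc{G}\oplus\R\rho\oplus\mc{K}$. On $(\ker L)^\perp$, $L$ has an inverse which is bounded on each Sobolev space $L^2_k$.

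{\rm(ii)} Any element of $\mc{G}$ can be written as $\LL_u\rho$ with $\|u\|_{L^2_{k+1}}\leq C_k\|\LL_u\rho\|_{L^2_k}$.

{\rm(iii)} $\mc{G}$ is orthogonal to every $h\in\Gamma({\bf 7}\otimes{\bf 7})$ with $D^2h=\lambda^2h$.
\end{prp}

\begin{prf}
Let $P_+$ and $P_-$ be the projections on $\Psi_+\otimes\Delta$ and $\Delta\otimes\Psi_-$. By Lemma~\ref{comm}, the pair $(D_+,P_+)$ commutes with the pair $(D_-,P_-)$, and $P_\pm D_\pm P_\pm=\lambda P_\pm$. Hence these operators, as well as $J$ and $L$, preserve each eigenspace $\{D^2=\nu^2\}$.

If $a$ is a unit vector in this eigenspace with $P_+a=a$, then $D_+a-\lambda a$ lies in $\ker P_+$ and has length $s=\sqrt{\nu^2-\lambda^2}$. The same holds for the other pair. So for $\nu^2\neq\lambda^2$, the eigenspace is an orthogonal sum of tensor products of the following two kinds of block, one for each pair:
$$
{\rm I}:\ D=\pm\nu,\ P=0,\qquad
{\rm II}:\ D=\begin{pmatrix}\lambda&s\\s&-\lambda\end{pmatrix},\ P=\begin{pmatrix}1&0\\0&0\end{pmatrix}.
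$$
On ${\rm I}\otimes{\rm I}$, the operator $2L$ is $2\lambda$ or $2\lambda\pm2\nu$, which is not zero. On the mixed products and on ${\rm II}\otimes{\rm II}$ it is given by
$$
\begin{pmatrix}-\lambda\pm\nu&s\\s&\lambda\pm\nu\end{pmatrix}\quad\mbox{and}\quad
\begin{pmatrix}0&s&s&0\\s&-2\lambda&0&s\\s&0&-2\lambda&s\\0&s&s&0\end{pmatrix}.
$$
The eigenvalues are $0,\pm2\nu$ and $0,-2\lambda,-\lambda\pm\sqrt{\lambda^2+4s^2}$ respectively. Each of these products contains a unit vector $a$ in ${\bf 7}\otimes{\bf 1}$ or ${\bf 1}\otimes{\bf 7}$. Its image under~(\ref{gauge}) lies in the same product and has length at least $s$, so it spans the kernel there.

For $\nu^2=\lambda^2$ we have $s=0$, and all four operators commute. The part in ${\bf 1}\otimes{\bf 1}$ is $\R\rho$ by Lemma~\ref{comm}~(iv). On the part in ${\bf 7}\otimes{\bf 1}$ we have $2L=D_+-\lambda$, while~(\ref{gauge}) is $D_++\lambda$. The kernel there consists of elements of $\mc{G}$, and likewise for ${\bf 1}\otimes{\bf 7}$. On the part in ${\bf 7}\otimes{\bf 7}$, which is orthogonal to $\mc{G}$, the kernel of $2L=D_++D_-+2\lambda$ is $\mc{K}$.

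As $D^2$ has discrete spectrum, the non--zero eigenvalues of $L$ are bounded away from $0$, and $s\geq C^{-1}(1+|\nu|)$ whenever $s\neq0$. This gives the estimates.
\end{prf}

\begin{lem}\label{symbol}
The first order system $d_H\chi=0$, $d_H\Box J\chi=0$, $\chi\perp\mc{G}$ has injective symbol.
\end{lem}

\begin{prf}
At a covector of length $\nu$, the symbols of $D_\pm$ decompose as above with $\lambda=0$ and $s=\nu$. The first and third conditions leave only the vectors $(0,1,-1,0)$ in ${\rm II}\otimes{\rm II}$. These are fixed by $J$ and are not annihilated by $D_+-D_-$.
\end{prf}

\section{Generalised $Spin(7)$--structures on a toric variety}\label{toric}

\subsection{A Monge--Amp\`ere equation}

Consider an open subset of a product of two complex surfaces, with holomorphic volume forms $\Omega'$ and $\Omega''$. Primes will always refer to the two factors. For a function $K$ let
$$
\Diamond K=i\partial'\bar\partial'K-i\partial''\bar\partial''K.
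$$
We call a Hermitian form $\omega=\omega'+\omega''$ {\em split} if it is locally of the form $\Diamond K$ on a dense open set. Then $d'\omega'=0$, $d''\omega''=0$ and $\partial\bar\partial\omega=0$, so that $H=i(\partial-\bar\partial)\omega$ is closed. Let $I_+$ be the product complex structure, and let $I_-$ be obtained by reversing it on the second factor. The following lemma is well--known in the physics literature~\cite{ghr},~\cite{hlruz}.

\begin{lem}\label{gcy}
If $\omega$ is split and $|\Omega'|=|\Omega''|$, then
$$
\Theta=\re\big(\Omega'\wedge e^{i\omega''}+\Omega''\wedge e^{i\omega'}\big)
$$
is a $d_H$--closed generalised $Spin(7)$--structure. It induces the metric of $\omega$ and $b=0$, and $e^{-\phi}$ is a constant multiple of $|\Omega'|$. The connection $\nabla^\pm$ preserves $I_\pm$ and has holonomy in $SU(4)$.
\end{lem}

\begin{prf}
Call the two summands $\Phi'$ and $\Phi''$. Then $d\Phi'=i\bar\partial'\omega''\wedge\Phi'=-H\wedge\Phi'$, and similarly $d_H\Phi''=0$. Both forms are annihilated by $\pi_+(T^{0,1}_{I_+})$. Moreover, $\Phi'$ is annihilated by $\pi_-(T^{1,0}_{I_-})$ and $\Phi''$ by its conjugate. Since they have the same length, we can write $\Phi'=f[\psi_+\otimes\psi_-]$ and $\Phi''=f[\psi_+\otimes\bar\psi_-]$, with $f$ a constant multiple of $|\Omega'|$ and unit pure spinors $\psi_\pm$ belonging to $I_\pm$. Hence $\Theta=2f[\re\psi_+\otimes\re\psi_-]$. We may multiply $\Omega'$ and $\Omega''$ by any constant phases, so Theorem~\ref{witt} gives $\nabla^\pm\psi_\pm=0$.
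\end{prf}

\begin{ex}
Take $\C^2\times\C^2$ with coordinates $(z,w)$, $\Omega'=dz_1\wedge dz_2$ and $\Omega''=dw_1\wedge dw_2$. Let $U$ be the set where $R_j=|z_j|^2+|w_j|^2\neq0$ for $j=1,2$, and
$$
\omega_0=\frac i2\sum_j\frac{dz_j\wedge d\bar z_j+dw_j\wedge d\bar w_j}{R_j}.
$$
Clearly $|\Omega'|=|\Omega''|$. With $x=(z_1/w_1,z_2/w_2)$ we have (cf.~\cite{rss})
\begin{equation}\label{potential}
\omega_0=\Diamond\Big(k(x)-\sum_j(\log|w_j|)^2\Big),\qquad
k(x)=\frac12\sum_j\int_0^{|x_j|^2}\frac{\log(1+s)}{s}\,ds.
\end{equation}
This is the Lie group $\R^2\times S^3\times S^3$, and $\nabla^\pm$ are its two flat connections.
\end{ex}

\subsection{Resolution of the singularities}

Fix $n\geq6$. Let $X$ be the minimal resolution of $\C^2/\Z_n$, for the diagonal subgroup $\Z_n\subset SU(2)$, and let $E_1,\ldots,E_{n-1}$ be the chain of exceptional curves. We denote by $\mc{C}\subset X\times X$ the preimage of $\mc{C}_0=U/(\Z_n\times\Z_n)$. Its complement has complex codimension 2. Hence $\mc{C}$ is simply--connected and $H^2(\mc{C})=H^2(X)\oplus H^2(X)$. The forms $\Omega'$ and $\Omega''$ extend without zeros.

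The following symmetries lift to $\mc{C}$.
\begin{itemize}
\item The torus $T^4$ rotates the coordinates. Let $T^2$ be the subtorus which preserves $\Omega'$ and $\Omega''$.
\item The group $\R^2$ rescales the pairs $(z_j,w_j)$, with generators $Y_1$, $Y_2$. It acts freely and properly, with compact quotient.
\item The maps $\jmath_1(z,w)=(w,z)$ and $\jmath_2(z,w)=(\bar z_2,-\bar z_1,\bar w_2,-\bar w_1)$.
\end{itemize}
We say that a split form $\omega$ is {\em symmetric} if $\jmath_1^*\omega=\omega$, $\jmath_2^*\omega=-\omega$, and if, where all coordinates are non--zero, $\omega=\omega_0+\Diamond u$ for an $\R^2\times T^4$--invariant function $u$.

The surface $X$ carries a torus--invariant ALE K\"ahler form $\varpi$ whose volume form is that of $\C^2/\Z_n$~\cite{kr},~\cite[Chapter 8]{jo}. We give all the $E_a$ the same area, so that $\varpi$ changes sign under $(x_1,x_2)\mapsto(\bar x_2,\bar x_1)$. Rescaling by a small $\tau>0$, we get a K\"ahler form with potential $\frac12|x|^2+O(\tau^4|x|^{-2})$ for $|x|\gg\tau$. On the other hand, $k(x)=\frac12|x|^2+O(|x|^4)$. We interpolate between the two potentials by a cut--off function on $\tau^{2/3}\leq|x|\leq2\tau^{2/3}$ and obtain a K\"ahler form $\varpi_\tau$ on $X$.

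Where $w_1w_2\neq0$, the function $x$ defines a holomorphic map from $\mc{C}$ to $X$. Guided by~(\ref{potential}), we put
\begin{equation}\label{approx}
\omega_\tau=(x^*\varpi_\tau)'-(x^*\varpi_\tau)''+\frac i2\sum_j\frac{dw_j\wedge d\bar w_j}{|w_j|^2},
\end{equation}
where the primes denote the components along the two factors. This agrees with $\omega_0$ for $|x|\geq2\tau^{2/3}$. We use $\jmath_1$ to make the same modification near $w=0$.

Let $r$ be an invariant function which equals $(\tau^2+|x|^2)^{1/2}$ near $z=0$, is given symmetrically near $w=0$, and is comparable to $1$ elsewhere. As $d''x_j=-x_jdw_j/w_j$, the second term in~(\ref{approx}) is $O(r^2)$. Hence $\omega_\tau$ is a symmetric split Hermitian form. Moreover,
\begin{equation}\label{error}
f_\tau=\log\big(|\Omega''|^2/|\Omega'|^2\big)
\end{equation}
is supported in $\{r\leq3\tau^{2/3}\}$ and satisfies $r^l|\nabla^lf_\tau|=O(\tau^{4/3})$ for all $l$.

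We shall twice argue by rescaling. Let $\tau\to0$ and choose points $q_\tau$ in a fundamental domain for $\R^2$. After passing to a subsequence, the pointed manifolds $(\mc{C},r(q_\tau)^{-2}\omega_\tau,q_\tau)$ converge smoothly on compact sets, together with their local product structure, to one of the following {\em three limits} (up to scale):
\begin{itemize}
\item[(a)] the regular part of $(\mc{C}_0,\omega_0)$, if $r(q_\tau)\not\to0$;
\item[(b)] the flat space $(\C^2\setminus0)/\Z_n\times\C^2$, if $r(q_\tau)\to0$ and $r(q_\tau)/\tau\to\infty$;
\item[(c)] the K\"ahler product $(X,\varpi)\times\C^2$, if $r(q_\tau)/\tau$ stays bounded.
\end{itemize}
In (b) and (c), the group which multiplies the pairs $(z_j,w_j)$ by complex scalars converges to the group of translations of the factor $\C^2$.

\begin{prp}\label{glue}
For small $\tau$ there is a symmetric split Hermitian form $\omega=\omega_\tau+\Diamond u$ on $\mc{C}$ with $|\Omega'|=|\Omega''|$, which has the same three limits as $\omega_\tau$.
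\end{prp}

\begin{prf}
We work with $\R^2\times T^4$--invariant functions which are odd under $\jmath_1$ and even under $\jmath_2$, as $f_\tau$ is. The equation reads $f_\tau+Pu+q(\Diamond u)=0$, where $q$ vanishes to second order at $0$ and
$$
Pu={\rm tr}_{\omega_\tau'}\,i\partial'\bar\partial'u+{\rm tr}_{\omega_\tau''}\,i\partial''\bar\partial''u.
$$
On the compact manifold $\mc{C}/\Z^2$ this operator is elliptic and has no term of order zero. Its kernel consists of the constants, and its cokernel is spanned by a positive, hence $\jmath_1$--invariant, density. So $P$ is bijective on odd functions.

Let $\|u\|_{l,m}$ be the supremum over $q$ of $r(q)^m$ times the $C^{l,1/2}$--norm of $u$ on a ball of small fixed radius about $q$, both taken in the metric $r(q)^{-2}\omega_\tau$. We claim that
$$
\|u\|_{2,1}\leq C\|Pu\|_{0,3}
$$
with $C$ independent of $\tau$. If not, the Schauder estimates produce a non--zero solution of $Pu=0$ on one of the three limits with $|u|\leq C/r$. In (a), the singular set has codimension 4, so $u$ extends smoothly to $U$. It is constant by the maximum principle, and odd, hence zero. In (b) and (c), $u$ is translation--invariant. It is thus a harmonic function on $\C^2\setminus0$ or on $X$ with $|u|\leq C/r$, and again zero. This proves the claim.

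Now $\|f_\tau\|_{0,3}=O(\tau^{10/3})$. Since $r\geq\tau$, we have
$$
\|q(\Diamond u)-q(\Diamond v)\|_{0,3}\leq C\tau^{-3}\big(\|u\|_{2,1}+\|v\|_{2,1}\big)\|u-v\|_{2,1}
$$
as long as $\|u\|_{2,1},\|v\|_{2,1}\ll\tau^3$. The contraction principle yields a solution with $\|u\|_{2,1}=O(\tau^{10/3})$. Thus $\Diamond u=O(\tau^{1/3})$ in the rescaled $C^{0,1/2}$--norms. By elliptic regularity, $u$ is smooth and $\Diamond u\to0$ in all rescaled $C^l$--norms.
\end{prf}

\subsection{Reduction to dimension 7}

We equip $\mc{C}$ with the form $\omega$ just constructed. Locally $\omega=\Diamond K$, where $K$ is torus--invariant and $Y_jK=-2\log|w_j|$ by~(\ref{potential}). Writing $Y_j=Y_j'+Y_j''$, we find
$$
Y_j^\flat=\tfrac12d'(Y'_jK)-\tfrac12d''(Y''_jK)=\tfrac12d(Y_j'K)+d\log|w_j|.
$$
A Killing field with closed dual is parallel for the Levi--Civita connection. As $Y_j\phi=-1$, the formula for the Ricci tensor in Theorem~\ref{witt} then gives $Y_j\llcorner H=0$. Consequently, $\mc{C}$ is a Riemannian product $\R^2\times N$ and $H$ is a form on $N$. The 6--manifold $N$ is closed and simply--connected, has $b_2(N)=2n-2$, and is acted on by $T^4$.

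Let $\partial_t$ and $\partial_\theta$ be the unit vectors along $Y_1+Y_2$ and $Y_1-Y_2$. They are orthogonal, because $\jmath_2$ fixes the first and reverses the second, while $\jmath_1$ fixes both. The vector fields
$$
\xi_\pm=I_\pm\partial_t,\qquad\eta_\pm=I_\pm\partial_\theta
$$
are $\nabla^\pm$--parallel. Together they span the Lie algebra of $T^4$, and $\eta_+,\eta_-$ span that of $T^2$.

The form $\Theta$ does not depend on $\theta$ and is homogeneous of some non--zero weight $\ell$ in $t$. As $Spin(7)$ acts transitively on $S^7$ with stabiliser $G_2$, we can write $\Theta=e^{\ell t}(dt\wedge\rho\pm\hat\rho)$ for an odd generalised $G_2$--structure $\rho$. The equation $d_H\Theta=0$ gives~(\ref{weak}) with $\lambda=\pm\ell$. Making $\theta$ periodic, we obtain the

\begin{thm}\label{base}
For small $\tau$, $\rho$ is a weakly integrable structure on $S^1\times N$. It is invariant under $\jmath_1$, $\jmath_2$ and the torus $\TT=S^1\times T^2$. The holonomy group of $\nabla^\pm$ is $SU(2)$, and $T=\R^3_\pm\oplus\R^4_\pm$, where $\R^3_\pm$ is spanned by $\partial_\theta,\eta_\pm,\xi_\pm$ and $\R^4_\pm$ is irreducible.
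\end{thm}

\begin{prf}
Invariance follows from the formula for $\Theta$. The holonomy group is a connected subgroup of $SU(4)$ which fixes two complex directions, so it lies in $SU(2)$. If it were a proper subgroup for a sequence $\tau\to0$, the curvature operator would have rank at most one. The same would hold for $X$ by the limit (c). But the curvature operator of $X$ is symmetric, trace--free and not zero.
\end{prf}

\section{The obstruction space}\label{obstr}

From now on $\rho$ is the structure of Theorem~\ref{base}, and all forms and sections are $\TT$--invariant. Let $\Delta=\Delta^\parallel\oplus\Delta^\perp$ be the splitting of either factor into the span of the parallel spinors and its complement $\R^4_\pm\cdot\Psi_\pm$. We put
$$
\mc{H}=\{h\in\Gamma(\Delta^\perp\otimes\Delta^\perp)\:|\:D^2h=\lambda^2h\}
$$
and write $\pr$ for the orthogonal projection on $\mc{H}$.

By Lemma~\ref{comm}~(iii), $c_\pm(\partial_\theta)$ and $c_\pm(\eta_\pm)$ anticommute with $D_\pm$. They commute with $D_\mp$. The volume element of $\R^3_\pm$ acts as a sign on each of $\Delta^\parallel$ and $\Delta^\perp$, so that on either summand
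\begin{equation}\label{quat}
c_\pm(\xi_\pm)=\varepsilon\,c_\pm(\partial_\theta)c_\pm(\eta_\pm),\qquad\varepsilon\in\{1,-1\}.
\end{equation}
Hence the parallel sections of $\Delta^\parallel\otimes\Delta^\parallel$, multiplied by $e^{-\phi}$, are spanned by eigenforms of $D_\pm$. The eigenvalue is $\lambda$ for the spinors $\Psi_\pm$, $\xi_\pm\cdot\Psi_\pm$ and $-\lambda$ for $\partial_\theta\cdot\Psi_\pm$, $\eta_\pm\cdot\Psi_\pm$. By Lemma~\ref{comm}~(iv), their orthogonal complement in $\{D^2=\lambda^2\}$ is $\mc{H}$. Therefore
\begin{equation}\label{Ksplit}
\mc{K}=\mc{K}^\parallel\oplus\mc{K}^\perp,\qquad
\mc{K}^\parallel=\big(\langle\partial_\theta,\eta_+\rangle\otimes\langle\partial_\theta,\eta_-\rangle\big)\cdot\rho,\qquad
\mc{K}^\perp=\mc{K}\cap\mc{H}.
\end{equation}

\begin{lem}\label{bfield}
If $\beta$ is a closed 2--form on $N$, then $\beta\wedge\rho=h_\beta+\LL_u\rho$ with $h_\beta\in\mc{K}^\perp$. The map $[\beta]\mapsto h_\beta$ is well--defined and injective on $H^2(N,\R)$.
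\end{lem}

\begin{prf}
The form $\beta\wedge\rho$ lies in $\ker L$, and in $\mc{G}$ if $\beta$ is exact. It is orthogonal to $\rho$. Since $\eta_+\llcorner\beta$ is the differential of an invariant function, we have $\beta(\eta_+,\eta_-)=0$. So it is also orthogonal to $\mc{K}^\parallel$.

Assume that $\beta\wedge\rho=\LL_{Y+\zeta}\rho$. Comparing the variations of $g$ and $b$, we see that $Y$ is a Killing field and $\beta=d\zeta+Y\llcorner H$. The class $[Y\llcorner H]$ does not change if we project $Y$ to $N$ and average it over $T^4$. A closed 6--manifold with an effective $T^5$--action has infinite fundamental group, so the average lies in the Lie algebra of $T^4$. This is spanned by parallel fields, whence $[Y\llcorner H]=0$ by Lemma~\ref{comm}~(iii).
\end{prf}

The form $\rho$ is not invariant under $T^4$. Its deformations are, if we regard them as tensors.

\begin{lem}\label{invariant}
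If $h=\underline{h}\cdot\rho\in\mc{K}^\perp$, then $\underline{h}$ is $T^4$--invariant.
\end{lem}

\begin{prf}
Write $\xi=\xi_+$ and $c=c_+(\xi)$. By~(\ref{quat}), $c\rho$ and $ch$ are eigenforms of $D_+$ with eigenvalues $\lambda$ and $-\lambda$. Lemma~\ref{comm}~(iii) gives $\mc{L}_\xi\rho=-\lambda c\rho$ and $\mc{L}_\xi h=\lambda ch$. As $c$ anticommutes with $c_+(\R^4_+)$,
$$
\lambda ch=\mc{L}_\xi h=(\mc{L}_\xi\underline{h})\cdot\rho-\lambda\,\underline{h}\cdot c\rho=(\mc{L}_\xi\underline{h})\cdot\rho+\lambda ch.
$$
Thus $\mc{L}_\xi\underline{h}=0$. The argument for $\xi_-$ is the same.
\end{prf}

Choose torus--invariant Thom forms for the curves $E_a\subset X$, with disjoint supports for disjoint curves. We shrink them by $\tau$ and pull them back by $x$ to closed 2--forms $\kappa_a$ on $N$. We can arrange that $\jmath_2^*\kappa_a=-\kappa_{n-a}$. The classes of the $\kappa_a$ and $\jmath_1^*\kappa_a$ form a basis of $H^2(N,\R)$. Near the support of $\kappa_a$ we have the closed 1--forms
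$$
\alpha=d\arg(w_1w_2),\qquad\alpha'=d\arg(w_1/w_2).
$$
Here $\alpha(\eta_\pm)=0$, while $\alpha(\xi_+)$ and $\alpha'(\eta_+)=-\alpha'(\eta_-)$ are non--zero constants. Let $W$ be the space of closed 3--forms spanned by the $\alpha\wedge\kappa_a$ and their images under $\jmath_1$.

\begin{prp}\label{detect}
Let $\tau$ be small. If $h\in\mc{K}^\perp$ is orthogonal to all $h_\beta$ and to $\Box(H'\wedge\rho)$ for all $H'\in W$, then $h=0$.
\end{prp}

\begin{prf}
Suppose that there are such forms with $\sup r|\underline{h}|=1$ for a sequence $\tau\to0$. We regard $\underline{h}$ as an $\R^2\times T^4$--invariant tensor on $\mc{C}$, rescale at a point where the supremum is attained, and normalise $\rho$ to have unit length there. Since $|Y_1+Y_2|\to\sqrt2$, the numbers $|\lambda|$ converge to the corresponding value for $\omega_0$. By elliptic estimates for $D_+$, we obtain a non--zero tensor $\underline{h}$ with $|\underline{h}|\leq C/r$ on one of the three limits.

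In case (a), $h$ extends to a weak, hence smooth, solution of $D_+h=-\lambda h$ on $S^1\times S^3\times S^3$. There all spinors are combinations of parallel ones, so $\underline{h}$ is parallel by Lemma~\ref{comm}~(iv). It is thus an element of $\mf{g}\otimes\mf{g}$, where $\mf{g}$ is the Lie algebra. The torus $T^4$ acts on the two factors by two independent copies of the adjoint action of a maximal torus, and $\R^4_\pm$ is the sum of the root spaces. So $\R^4_+\otimes\R^4_-$ has no invariant element, a contradiction.

In the other two cases we may assume that the base points approach $z=0$. The rescaled $H$, $d\phi$ and $\lambda$ tend to zero. The field $\xi_++\xi_-$ rotates $z$ only, as does $\eta_++\eta_-$, so both have length $O(r)$. Hence $\R^3_+$ and $\R^3_-$ converge to the same flat factor $\R^3\subset\C^2$. In the limit $\rho$ is parallel, and $h$ is translation--invariant, closed and coclosed. In case (b), its components are harmonic functions on $\C^2\setminus0$ bounded by $C/r$, so they vanish.

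In case (c), contracting $\Theta$ with $\partial_t$ gives, up to a constant factor,
$$
\rho=\sigma_0\wedge(1-vol_X)+\sigma_1\wedge\varpi+\sigma_2\wedge\re\Omega'+\sigma_3\wedge\im\Omega'
$$
on $\R^3\times X$. Here the $\sigma_\mu$ form an orthogonal basis of $\Lambda^{od}\R^3$, and $\sigma_0-i\sigma_1=\partial_t\llcorner\Omega''$. So $\sigma_0$ and $\sigma_1$ are 1--forms which annihilate $\xi_+$. The tensor $\underline{h}\in TX\otimes TX$ acts on the forms of $X$ and maps $\R(1-vol_X)\oplus\Lambda^2_+$ to $\R(1+vol_X)\oplus\Lambda^2_-$. Thus
$$
h=\sum\sigma_\mu\wedge\big(f_\mu(1+vol_X)+\gamma_\mu\big)
$$
for functions $f_\mu$ and anti--self--dual forms $\gamma_\mu$. As $h$ is closed and decays, $f_\mu=0$ and $d\gamma_\mu=0$.

On $\R^4\setminus0$ there are no homogeneous closed and coclosed 2--forms of order $r^m$ with $-4<m<0$. Therefore $\gamma_\mu=O(r^{-3})$, and such a form is determined by its class in $H^2(X)$~\cite[Section 8.4]{jo}. By Lemma~\ref{invariant}, $\underline{h}$ commutes with the rotations of $X$. Hence $\gamma_2+i\gamma_3$, the image of $\Omega'$, has non--zero weight under these rotations. Since they act trivially on $H^2(X)$, we get $\gamma_2=\gamma_3=0$.

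It remains to use the orthogonality conditions. Their integrands are supported where $r=O(\tau)$. The form $\alpha$ tends to a non--zero multiple of $\xi_+^\flat$ after normalisation, so both
$$
g(\kappa_a\wedge\rho,h)\quad\mbox{and}\quad\langle\alpha\wedge\kappa_a\wedge\rho,h\rangle
$$
converge, the first to a non--zero constant times $\kappa_a\wedge\gamma_0$ and the second to a non--zero constant times $\kappa_a\wedge\gamma_1$. Moving the base point by $T^4$ does not affect $\underline{h}$ and changes $\rho$ only through the phases of $\Omega'$ and $\Omega''$. This leaves $\gamma_0$, $\gamma_1$ and $\sigma_0\wedge\sigma_1$ unchanged, so the limits are the same along the torus orbits, and the convergence is uniform. We conclude that $\int_X\kappa_a\wedge\gamma_0=\int_X\kappa_a\wedge\gamma_1=0$ for all $a$. Hence $h=0$, a contradiction.
\end{prf}

We now fix $\tau$ so that Theorem~\ref{base} and Proposition~\ref{detect} hold.

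\section{Weakly integrable structures on circle bundles}

\subsection{A family of differentials}

Consider the closed forms
$$
\begin{array}{ccl}
F_1&=&(1+\jmath_1^*)(\kappa_1+\kappa_{n-1}),\\[2pt]
F_2&=&(1+\jmath_1^*)(\kappa_3+\kappa_{n-3}),\\[2pt]
H_1&=&(1+\jmath_1^*)\big(\alpha'\wedge(\kappa_1-\kappa_{n-1})\big)
\end{array}
$$
on $N$. As $n\geq6$, we have $F_1\wedge F_2=0$. Under $\jmath_2$, the $F_i$ are odd and $H_1$ is even. The form $\eta_\pm\llcorner\kappa_a$ is the differential of a function with compact support in $X$. It follows that
\begin{equation}\label{classes}
[\eta_\pm\llcorner H']=0\ \mbox{ for }H'\in W,\qquad
[\eta_\pm\llcorner H_1]=\alpha'(\eta_+)\,(\pm1+\jmath_1^*)[\kappa_1-\kappa_{n-1}].
\end{equation}
In particular, $[F_1]$, $[F_2]$ and $[\eta_\pm\llcorner H_1]$ are linearly independent.

Write $\vartheta=d\theta$, and let $(v_1,v_2)$ be the pair of sections $(\partial_\theta,\vartheta)$ of $E$ {\em in either order}. For $p\in\R^3$ and $H'\in W$ we put
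\begin{equation}\label{dp}
d_{p,H'}=d_H+p_1F_1\wedge v_1\bullet{}+p_2F_2\wedge v_2\bullet{}+(p_3H_1+H')\wedge.
\end{equation}
This is a symmetric operator on $S^1$--invariant forms with square zero. It has a geometric meaning. If $v_i=\partial_\theta$, $v_j=\vartheta$ and $p_i>0$, take the principal $\R/p_i\Z$--bundle over $N$ with Euler class $[F_i]$, and read $\vartheta$ as a connection form with $d\vartheta=p_iF_i$. Then~(\ref{dp}) is the differential on invariant forms of this bundle, twisted by the closed 3--form
$$
H+p_3H_1+H'+p_jF_j\wedge\vartheta.
$$
The map $\rho\mapsto\hat\rho$ is algebraic, so it does not depend on these parameters.

Let $\Gamma$ be the group generated by $\TT$, $\jmath_1$ and $\jmath_2$. It commutes with~(\ref{dp}) if $H'$ is $\Gamma$--invariant, and in this section all spaces are replaced by their $\Gamma$--invariant parts. The map $\jmath_1$ fixes $\partial_\theta,\eta_+$ and reverses $\eta_-$, whereas $\jmath_2$ fixes $\eta_\pm$ and reverses $\partial_\theta$. So of $\mc{K}^\parallel$ only the line spanned by $Z\rho$ remains, where
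$$
Z=c_+(\partial_\theta)c_-(\partial_\theta)=[\vartheta\bullet,\partial_\theta\bullet]\in\mf{spin}(E).
$$
This deformation changes the length of the circle. Let
$$
\mc{S}=\mc{G}\oplus\{h_\beta\}\oplus\R Z\rho,
$$
and let $\mc{O}$ be the orthogonal complement of $\{h_\beta\}$ in $\mc{K}^\perp$. Then $\ker L=\mc{S}\oplus\R\rho\oplus\mc{O}$. By Proposition~\ref{detect} and averaging, the projection of $\Box(W\wedge\rho)$ to $\mc{O}$ is onto. We choose a subspace $W_0\subset W$ on which it is an isomorphism.

\begin{prp}\label{reduction}
For small $p$ there are a generalised $G_2$--structure $\rho_p$ of class $L^2_{10}$, a number $\lambda_p$ and a form $H_p\in W_0$, which depend smoothly on $p$ and equal $\rho$, $\lambda$ and $0$ at $p=0$, with the following property. Let $d_p=d_{p,H_p}$ and
$$
m_i(p)=\int\langle F_i\wedge v_i\bullet\rho_p,\rho_p\rangle.
$$
If $p_1m_1(p)=p_2m_2(p)$, then $\rho_p$ is smooth and $d_p\rho_p=\lambda_p\hat\rho_p$.
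\end{prp}

\begin{prf}
Let $\mc{B}$ be the Banach space of forms $\chi\perp\ker L$ with $\chi,d\chi\in L^2_{10}$. Since $\Box d_H=L+\lambda J$, Proposition~\ref{linear} shows that $L$ maps $\mc{B}$ isomorphically onto $L^2_{10}\cap(\ker L)^\perp$. For $\rho'=\rho+\chi$, consider
$$
\mc{E}=d_{p,H'}\rho'-\lambda'\hat{\rho'}.
$$
This is a smooth function of $(p,\chi,\lambda',H')\in\R^3\times\mc{B}\times\R\times W_0$ near $(0,0,\lambda,0)$, with values in $L^2_{10}$. Project $\Box\mc{E}$ to $\mc{S}^\perp=(\ker L)^\perp\oplus\R\rho\oplus\mc{O}$. The derivative with respect to $(\chi,\lambda',H')$ is the projection of
\begin{equation}\label{derivative}
L\dot\chi-\dot\lambda\rho+\Box(\dot H'\wedge\rho),
\end{equation}
which is triangular with invertible diagonal. The implicit function theorem provides $\rho_p$, $\lambda_p$ and $H_p$ with $\Box\mc{E}\in\mc{S}$. By Proposition~\ref{linear}~(ii),
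$$
\Box\mc{E}=(\LL_u+\beta\wedge{}+cZ)\rho,\qquad\|u\|_{L^2_1}+|\beta|+|c|\leq C\|\mc{E}\|_{L^2},
$$
where $\beta$ lies in a fixed finite--dimensional space of closed forms on $N$.

Let $\LL^p$ be defined like $\LL$, using $d_p$. The operator $S=\LL^p_u+\beta\wedge$ is skew and commutes with $d_p$, and it preserves $\int\mc{Q}$. Therefore $\int\langle\mc{E},S\rho_p\rangle=0$. The operator $Z$ is skew and preserves $\mc{Q}$, so
$$
\int\langle\mc{E},Z\rho_p\rangle=-\frac12\int\langle[Z,d_p]\rho_p,\rho_p\rangle=\pm(p_1m_1-p_2m_2).
$$
If this vanishes too, then
$$
0=\int\langle\mc{E},(S+cZ)\rho_p\rangle\geq(1-C|p|)\,\|\mc{E}\|^2_{L^2},
$$
and $\mc{E}=0$. In this case also $d_p\hat\rho_p=0$, and $\rho_p-\rho\perp\mc{G}$. By Lemma~\ref{symbol}, these three equations form a quasilinear first order system with injective symbol. Hence $\rho_p$ is smooth.
\end{prf}

\subsection{The length of the circle}

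The remaining equation can be computed to leading order.

\begin{lem}\label{second}
For $i=1,2$ we have $m_i(0)=0$ and
$$
\frac{\partial m_i}{\partial p_i}(0)=-\frac1\lambda\,\|h_{F_i}\|^2.
$$
\end{lem}

\begin{prf}
Drop the index $i$. Let $F\wedge\rho=h_F+\LL_u\rho$, and put
$$
s=\Box(v\bullet F\wedge\rho),\qquad k=\Box(v\bullet h_F)=\tfrac12\big(c_-(\partial_\theta)\pm c_+(\partial_\theta)\big)h_F.
$$
The two summands of $k$ lie in $\Gamma({\bf 7}\otimes{\bf 7})$, and the eigenvalues of $(D_+,D_-)$ on them are $(-\lambda,\lambda)$ and $(\lambda,-\lambda)$. So $Lk=\lambda k$ and $\|k\|^2=\frac12\|h_F\|^2$.

On invariant forms $v\bullet$ anticommutes with $d_H$. Hence~(\ref{LA}) gives $L(v\bullet u\bullet\rho)=-\Box(v\bullet\LL_u\rho)$, and therefore
$$
s=Lk',\qquad k'=\lambda^{-1}k-v\bullet u\bullet\rho.
$$
In particular $s\perp\ker L$, so that $m(0)=(s,\rho)=0$. In view of~(\ref{derivative}), it also follows that the derivative of $\rho_p$ with respect to $p_i$ is $-L^{-1}s$. The derivative of $m$ is thus $-2(s,L^{-1}s)=-2(s,k')$. As $v\bullet$ is skew and has square zero, $(s,v\bullet u\bullet\rho)=(k,v\bullet u\bullet\rho)=0$. Consequently,
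$$
(s,k')=\lambda^{-1}(Lk',k)=(k',k)=\lambda^{-1}\|k\|^2,
$$
whence the assertion.
\end{prf}

\begin{thm}\label{existence}
There is a constant $R$ with the following property. If $\delta$ is small, then for every sufficiently small $\epsilon>0$ there is a $y\in(0,R)$ such that $d_p\rho_p=\lambda_p\hat\rho_p$ for $p=\epsilon(1,y,\delta)$.
\end{thm}

\begin{prf}
By Lemma~\ref{second}, the function $-\lambda\epsilon^{-2}(p_1m_1-p_2m_2)$ converges as $\epsilon\to0$, uniformly on compact sets, to
$$
\|h_{F_1}\|^2-y^2\|h_{F_2}\|^2+c_0y+\delta(c_1+c_2y)
$$
for some constants $c_j$. Both norms are non--zero by Lemma~\ref{bfield}. For large $R$ and small $\delta$, the limit is positive at $y=0$ and negative at $y=R$. Now apply the intermediate value theorem and Proposition~\ref{reduction}.
\end{prf}

\section{Holonomy and $T$--duality}

We choose $\delta\neq0$ so small that, in addition,
\begin{equation}\label{delta}
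|\delta|\,\|h_{\eta_\pm\llcorner H_1}\|<\inf_{y\in\R}\|h_{F_1+yF_2}\|.
\end{equation}
We write $\rho_\epsilon$, $d_\epsilon$ and $\LL^\epsilon$ for the solutions of Theorem~\ref{existence} and their operators. The action of $\TT$ lifts to the circle bundle, preserving the connection form and $\rho_\epsilon$.

\begin{prp}\label{irreducible}
For small $\epsilon$, neither of the two connections of $\rho_\epsilon$ preserves a proper non--zero $\TT$--invariant subbundle of $T$.
\end{prp}

\begin{prf}
We treat $\nabla^+$, the other case being the same, and drop the subscript of $\eta_+$, $\xi_+$, $\R^3_+$ and $\R^4_+$. Write $\rho_\epsilon=U_\epsilon\bullet\rho$ for an invariant section $U_\epsilon=1+O(\epsilon)$ of $\R^*\times Spin(E)$, where estimates are in $C^3$. Then $U_\epsilon$ identifies the bundles $V_+$ of $\rho$ and of $\rho_\epsilon$, together with their $G_2$--structures. On invariant sections, the connection of $\rho_\epsilon$ becomes $\nabla^++A_\epsilon$ for a $\mf{g}_2$--valued 1--form $A_\epsilon=O(\epsilon)$.

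Suppose that there are parallel invariant subbundles for a sequence $\epsilon\to0$, with orthogonal projections $\Pi_\epsilon$. Passing to complements, we may assume that the rank is at most 3. For a subsequence, $A_\epsilon/\epsilon\to A$, $y\to y_0$ and $\Pi_\epsilon\to\Pi$ uniformly, and $\Pi$ is $\nabla^+$--parallel. As $\R^4$ is irreducible, the image of $\Pi$ lies in $\R^3$. It therefore contains a non--zero parallel field $Y$.

For an invariant $T$--valued 1--form $\gamma$, put
$$
\{\gamma\}=\pr\sum c_+\big(\gamma(e_i)\big)c_-(e_i)\rho\in\mc{H}.
$$
This only depends on the $\R^4$--component of $\gamma$. By~(\ref{conn}) and Proposition~\ref{linear}~(iii), it vanishes if $\gamma$ is the covariant derivative of a vector field. Now $\nabla^+(\Pi_\epsilon Y)=\Pi_\epsilon A_\epsilon Y-A_\epsilon\Pi_\epsilon Y$. Applying $\{\cdot\}$, dividing by $\epsilon$ and passing to the limit, we get
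$$
\{AY\}=0.
$$
We shall reach a contradiction by showing that $h_1=\{A\partial_\theta\}$, $h_2=\{A\eta\}$ and $h_3=\{A\xi\}$ are linearly independent.

Let $Y'$ be $\partial_\theta$ or $\eta$, and $v=\pi_+(Y')$. By Lemma~\ref{comm}~(iii), $\LL_v\rho_\epsilon=-\mc{L}_{Y'}\rho_\epsilon=0$. Therefore
$$
\LL^\epsilon_{U_\epsilon v}\rho_\epsilon=(\LL^\epsilon_v-\LL_v)\rho+\LL_{U_\epsilon v-v}\rho+O(\epsilon^2).
$$
We apply $\pr$. By~(\ref{conn}) for $\rho_\epsilon$, the left hand side gives $\pm\frac12\{A_\epsilon Y'\}+O(\epsilon^2)$. The second term on the right gives zero. From~(\ref{dp}) we read off
$$
\LL^\epsilon_v-\LL_v=\left\{\begin{array}{ll}\pm(p_1F_1-p_2F_2)\wedge&\mbox{if }Y'=\partial_\theta,\\[3pt]
-\big(\eta\llcorner(p_3H_1+H_p)\big)\wedge{}-\sum p_i(\eta\llcorner F_i)\wedge v_i\bullet&\mbox{if }Y'=\eta.\end{array}\right.
$$
(For $\nabla^-$, the first line is $(p_1F_1+p_2F_2)\wedge$.) Here $\eta\llcorner F_i=d\mu_i$ for an invariant function $\mu_i$, and $d\mu_i\wedge v_i\bullet\rho=\LL_{\mu_iv_i}\rho\in\mc{G}$. Using~(\ref{classes}), we obtain
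$$
h_1=\pm2h_{F_1-y_0F_2},\qquad h_2=\pm2\delta\,h_{\eta\llcorner H_1}.
$$
These lie in $\mc{K}$, and they are linearly independent by Lemma~\ref{bfield}.

The subspace $\R^3$ is associative, so $\xi=\pm\partial_\theta\times\eta$, and $A$ acts by derivations of the cross product. On $\R^4\cong\Delta^\perp$, the cross product with a vector of $\R^3$ is Clifford multiplication up to sign. For a parallel field, this is skew and preserves $\mc{H}$, so it commutes with $\pr$. Hence
$$
h_3=\pm\big(c_+(\partial_\theta)h_2-c_+(\eta)h_1\big).
$$
This is not zero, because $\|h_2\|<\|h_1\|$ by~(\ref{delta}). It satisfies $D_+h_3=\lambda h_3$, whereas $h_1$ and $h_2$ have eigenvalue $-\lambda$. So the three forms are indeed independent.
\end{prf}

To change the parity we use $T$--duality~\cite{bem},~\cite[Section 6]{wi}. On invariant forms it is given by $\rho\mapsto\rho^t=(\partial_\theta-\vartheta)\bullet\rho$. This is the action of an element of $Pin(E)$, which exchanges $\partial_\theta$ and $\vartheta$. It takes generalised $G_2$--structures to generalised $G_2$--structures of the opposite parity, preserves companions up to sign, and identifies the bundles $V_\pm$. Moreover,
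$$
(d_p\,\cdot\,)^t=-d_p^t(\,\cdot\,^t),
$$
where $d_p^t$ is~(\ref{dp}) with $v_1$ and $v_2$ interchanged. So it preserves weak integrability. By~(\ref{conn}), it also identifies the connections $\nabla^\pm$ on invariant sections of $V_\pm$.

We can now prove our main result.

\begin{thm}\label{main}
For $n\geq6$, let $M_n$ be the circle bundle over $N$ with Euler class $[F_1]$. It is a closed, simply--connected 7--manifold with $b_2(M_n)=2n-3$. It carries weakly integrable generalised $G_2$--structures of even type and of odd type for which
$$
{\rm Hol}(\nabla^+)={\rm Hol}(\nabla^-)=G_2.
$$
\end{thm}

\begin{prf}
The integral of $F_1$ over a copy of the sphere $E_2$ is $1$. Hence $M_n$ is simply--connected, and $b_2(M_n)=b_2(N)-1$.

For $(v_1,v_2)=(\partial_\theta,\vartheta)$, the form $\rho_\epsilon$ is a weakly integrable structure of odd type on $M_n$. For $(v_1,v_2)=(\vartheta,\partial_\theta)$, the form $\rho_\epsilon^t$ is one of even type on $M_n$. In both cases, Proposition~\ref{irreducible} shows that for small $\epsilon$ there is no proper non--zero invariant subbundle parallel for $\nabla^+$ or for $\nabla^-$.

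Let $G\subset G_2$ be either of the holonomy groups. It is connected. The metric and the torsion converge to those of $S^1\times N$ as invariant tensors, and so does the curvature. In particular, $G$ is not trivial. The isotypic components of $\R^7$ define parallel subbundles which are invariant under $\TT$, so there is only one. As $7$ is prime, $G$ acts irreducibly.

The only proper subalgebra of $\mf{g}_2$ which is irreducible on $\R^7$ is the principal $\mf{so}(3)$~\cite{dy}. All its elements have eigenvalues proportional to $0,\pm i,\pm2i,\pm3i$. But by Theorem~\ref{base}, the Lie algebra of $G$ contains curvature endomorphisms which converge as $\epsilon\to0$ to a non--zero element of $\mf{su}(2)$, and such an element has a 3--dimensional kernel. Hence $G=G_2$ for small $\epsilon$.
\end{prf}

\begin{cor}
There are infinitely many homotopy types of closed, simply--connected 7--manifolds which carry a metric and a closed non--zero 3--form $H$, such that each of the two connections with torsion $\pm H$ has exactly one parallel spinor up to scale and no non--zero parallel vector field.
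\end{cor}

\begin{rmk}
Each of the three parameters in~(\ref{dp}) has its own task. The Euler class $p_1F_1$ makes the manifold simply--connected. The dual class $p_2F_2$ stabilises the length of the circle. The class $p_3H_1$ destroys the parallel fields $\eta_\pm$. The fields $\xi_\pm$ then disappear as well, because $h_3$ has a different eigenvalue from $h_1$ and $h_2$. This last step, like Lemma~\ref{second}, depends on $\lambda\neq0$ and has no analogue for torsion--free $G_2$--structures.
\end{rmk}

\end{document}
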